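\documentclass[11pt, oneside, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\setlist[enumerate,1]{label={\arabic*.}, ref=\arabic*}

\begin{document}

\title[Causal injectivity radius of rough Einstein metrics]{The causal injectivity radius of rough Einstein metrics and applications to causality theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a lower bound for the causal injectivity radius of a Lorentzian metric which uses no bound on the Riemann tensor. Suppose that $\partial g\in L^2_tC^\alpha_x$ and $\Ric\in L^1_tC^\alpha_x$ for some $\alpha>0$. Then, in a neighbourhood of definite size, causal geodesics are determined by their initial velocities, and two causally related points are joined by exactly one of them, which is the only longest curve between these points. Each of these properties fails for general $C^{1,\alpha}$ metrics. The result applies to every $C^{1,\alpha}$ weak solution of the vacuum Einstein equations, and to the $H^s$ solutions with $s>2$ in dimension $3+1$, which need not be Lipschitz. As consequences we obtain for these spacetimes the push-up property and the fact that an isometry is determined by its $1$-jet.
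\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we show that the Einstein equations restore the classical local theory of causal geodesics well below its usual threshold of $C^{1,1}$ regularity. We first state the main estimate, which holds for any metric with a H\"older continuous Ricci tensor. Points of $\mathbb R^{1+n}$ are written $(t,x)$, the Minkowski metric is $\eta=-dt^2+|dx|^2$, and $\partial g$ stands for all first derivatives of the components of $g$. The Ricci tensor is taken in the sense of distributions. A \emph{geodesic} is any solution of the geodesic equation, see Subsection \ref{sub:rough}.

\begin{thm}\label{main}(Causal injectivity radius estimate)
Let $n\ge2$ and $\alpha\in(0,1)$. There is $c(n,\alpha)\in(0,1)$ with the following property. Let $g$ be a continuous Lorentzian metric on $(-1,1)\times B_1\subset\mathbb R^{1+n}$ with $g(0)=\eta$ and
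\begin{equation}\label{hyp}
\|\partial g\|_{L^2_tC^\alpha_x}^2+\|\Ric_g\|_{L^1_tC^\alpha_x}\le\Lambda
\end{equation}
for some $\Lambda\ge1$. Then the following hold in the diamond $D=\{2|t|+|x|<c/\Lambda\}$.
\begin{enumerate}
\item Every causal vector is the initial velocity of exactly one inextendible geodesic.
\item If there is a future directed causal curve from $p$ to $q\ne p$, then up to parametrization there is exactly one causal geodesic from $p$ to $q$. Every other causal curve from $p$ to $q$ is strictly shorter. In particular, if the geodesic is null there is no other such curve.
\item Let $t\mapsto(t,x_i(t))$, $i=1,2$, be reparametrized causal geodesics with $x_1(s)=x_2(s)$. Let $z_i(t)$ be their lengths over $[s,t]$, and put $X_i=(x_i,z_i)$. Then for $t\ge s$,
\begin{equation}\label{cone}
\big|X_1(t)-X_2(t)-(t-s)\big(X_1'(s)-X_2'(s)\big)\big|\le\tfrac12(t-s)\,|X_1'(s)-X_2'(s)|.
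\end{equation}
\end{enumerate}
\end{thm}

The size of $D$ is the same for all causal directions, so the estimate does not degenerate as a timelike geodesic approaches the light cone. No gauge condition is imposed, and $g$ need not be a limit of smooth solutions of any equation. There are two main cases of interest.

\begin{cor}\label{holder}(H\"older differentiable Einstein metrics)
Let $g$ be a $C^{1,\alpha}$ Lorentzian metric on a manifold of dimension at least $3$ whose Ricci tensor is of class $C^\alpha$, for instance a weak solution of the vacuum equations with any cosmological constant. Then every point has a coordinate neighbourhood in which statements 1--3 of Theorem \ref{main} hold.
\end{cor}

\begin{cor}\label{sobolev}(Rough solutions of the Cauchy problem)
The same conclusion holds for the $H^s$ solutions, $s>2$, of the vacuum equations in wave coordinates in dimension $3+1$ given by the local existence theory of \cite{KR05a,ST05,W17}. More generally, it holds for every continuous Ricci flat metric with spacelike slices which satisfies the Strichartz estimate \eqref{strichartz}.
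\end{cor}

For $C^{1,1}$ metrics the exponential map is bi-Lipschitz and causal geodesics are locally maximizing \cite{KSS14,M15}. Below this regularity the theory breaks down. For each $\alpha<1$ there are $C^{1,\alpha}$ metrics with branching geodesics, and others with timelike geodesics which do not maximize between any two of their points. These examples go back to Hartman and Wintner \cite{HW51}; see \cite{SS18} for Lorentzian versions. The converse implication does survive, since maximizers of a Lipschitz metric are geodesics in the sense of Filippov \cite{LLS21}.

The solutions produced by the Sobolev theory of the Einstein equations lie in the range where these examples occur. So far this has been handled by avoiding geodesics or by making assumptions on them. The construction of maximal developments of Sobolev data in \cite{C13} replaces the classical arguments with geodesics by the causality theory of continuous metrics from \cite{CG12}. The $C^1$ Hawking--Penrose theorem of \cite{KOSS22} assumes that maximizing causal geodesics do not branch. To our knowledge it has been open whether the field equations themselves exclude the Hartman--Wintner phenomenon, even for Ricci flat metrics of class $C^{1,\alpha}$. In Riemannian signature they do, because Einstein metrics are smooth in harmonic coordinates. In Lorentzian signature gravitational waves prevent any such gain of regularity. Corollaries \ref{holder} and \ref{sobolev} answer the question affirmatively.

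Theorem \ref{main} also gives an a priori estimate for smooth metrics. The injectivity radius estimates of Chen--LeFloch \cite{CL08} assume a pointwise bound on the Riemann tensor, and those of Grant--LeFloch \cite{GL10} for null cones assume a one-sided curvature bound. The closest earlier results concern null hypersurfaces. They are the estimates for wave fronts in the low regularity existence theory \cite{KR05b,ST05,W17}, and the bound of Klainerman--Rodnianski \cite{KR08} on the injectivity radius of null cones in smooth vacuum spacetimes, which uses $L^2$ curvature and control of a time foliation. Our theorem also covers timelike geodesics, and it applies to every solution of the geodesic equation of the rough metric itself.

Call a connected, time oriented manifold with a continuous Lorentzian metric \emph{admissible} if every point is the origin of a chart in which a constant multiple of the metric satisfies the hypotheses of Theorem \ref{main}.

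\begin{thm}\label{apps}(Causality theory of admissible spacetimes)
Let $(M,g)$ be admissible.
\begin{enumerate}
\item A causal curve is locally maximizing if and only if it is a reparametrized geodesic.
\item Near the origin of $T_pM$, the exponential map is injective on causal vectors and locally bi-Lipschitz on timelike vectors.
\item If a causal curve from $p$ to $q$ is not a reparametrized null geodesic, then $p$ and $q$ are joined by a piecewise $C^1$ timelike curve.
\item A $C^1$ isometry $F$ of $M$ with $F(p)=p$ and $dF_p=\mathrm{id}$ for some $p$ is the identity.
\end{enumerate}
\end{thm}

Statement 3 holds for all Lipschitz metrics and fails for general H\"older continuous ones \cite{CG12}. Statement 4 is proved for $C^{1,1}$ metrics in \cite[Proposition 2.4]{C13}, as a step towards the existence of maximal developments.

In Subsection \ref{sub:example} we show that H\"older continuity of $\Ric$ cannot be weakened to continuity. We do not know whether one can take $\alpha=0$ for Ricci flat metrics, and our results do not reach the $H^2$ solutions of \cite{KRS15}. We make no claim about spacelike geodesics.

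\subsection{Outline of the paper and of the proof}
Causal geodesics of $g$ are the projections of null geodesics of $G=g+dz^2$, with $z$ recording proper time. This is a standard device, see for example \cite{M19}. It preserves \eqref{hyp}, so it is enough to study null geodesics in every dimension.

For smooth $G$ we follow a round wave front as it moves along its null normals. Its expansion obeys the Raychaudhuri equation, in which the only curvature term is Ricci. At each fixed time the expansion is also an elliptic operator applied to the front, so it controls the whole second fundamental form. This pairing of a transport equation with an elliptic one is taken from \cite{KR05b,ST05}. It bounds the second fundamental form by a square integrable function of time. Controlling the distortion of a flow of geodesics by such a bound, and deducing that geodesics do not branch, is a technique used under Riemannian lower Ricci bounds by Colding--Naber \cite{CN12} and Deng \cite{D25}.

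Three difficulties arise in passing to the rough metric.

\begin{itemize}[leftmargin=0.5cm]
\item The smooth approximations must have wider light cones than $g$ and must still satisfy \eqref{hyp}. Since $g$ is not Lipschitz, widening the cones by a constant amount does not keep the Ricci bound. We widen them by an amount depending on $t$, and use that $\partial_t^2g_{00}$ does not occur in the curvature. This is done in Section \ref{sec:prelim}.
\item The front estimate of Section \ref{sec:front} only controls Jacobi fields tangent to the contact distribution of the cosphere bundle. So the approximate flows are Lipschitz only for the Carnot--Carath\'eodory distance, and with constants that are unbounded in time. This is the subject of Section \ref{sec:dist}.
\item The geodesic equation of $g$ could have solutions which are not limits of geodesics of the approximations. Over a time $\delta$, two solutions with the same data separate by roughly $\delta^{2+\alpha}$ in position. The square root lost in the Carnot--Carath\'eodory distance still leaves $\delta^{1+\alpha/2}$, and these errors can be summed. This is carried out in Section \ref{sec:limit}, which ends with the proof of Theorem \ref{main}.
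\end{itemize}

Section \ref{sec:apps} contains the applications.

\section{Preliminaries}\label{sec:prelim}

Throughout, $C$ denotes a constant depending only on $n$ and $\alpha$. We write $\|\cdot\|_\alpha$ for the $C^\alpha$ norm (supremum plus H\"older seminorm) at a fixed time. A measurable function $f$ belongs to $L^p_tC^\alpha_x$ if $t\mapsto\|f(t,\cdot)\|_\alpha$ is in $L^p$. Norms without a subscript and dot products are Euclidean, and $|v|_g=\sqrt{-g(v,v)}$ for causal $v$.

\subsection{Rough metrics and their geodesics}\label{sub:rough}
Let $g$ be continuous with $\partial g\in L^2_tC^\alpha_x$. The coordinate formula for the Ricci tensor has the form
\begin{equation}\label{ricci}
\Ric_g=\partial_\mu\big(A^{\mu\nu}(g)\,\partial_\nu g\big)+B(g)(\partial g,\partial g),
\end{equation}
with $A$ and $B$ smooth functions of the nondegenerate matrix $g$. It defines $\Ric_g$ as a distribution.

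The mollifications of $\partial g$ converge locally in $L^2_tC^0_x$. Therefore, along any Lipschitz curve $t\mapsto(t,x(t))$, the function $g(t,x(t))$ is absolutely continuous and the chain rule holds for a.e.\ $t$. For a.e.\ $t$ the Christoffel symbols $\Gamma(t,\cdot)$ are defined at every $x$. A \emph{geodesic} is a $C^1$ curve $\gamma$, with $\dot\gamma$ locally absolutely continuous and $dt(\dot\gamma)\neq0$, such that $\ddot\gamma+\Gamma(\dot\gamma,\dot\gamma)=0$ a.e. For causal geodesics of a $C^1$ metric with spacelike slices this is the usual notion. By the chain rule, $g(\dot\gamma,\dot\gamma)$ is constant along a geodesic.

Causal curves are locally Lipschitz, with future (or past) directed causal velocity a.e., and their length is $L_g(\gamma)=\int|\dot\gamma|_g$. Such a curve is \emph{locally maximizing} if every parameter lies in a relatively open interval on which the curve is longest, between any two of its points, among causal curves in some neighbourhood.

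Put $d=n+1$, $X=(x,z)\in\mathbb R^d$ and
\[
G=g+dz^2 .
\]
The nonzero Christoffel symbols and Ricci components of $G$ are those of $g$. If $\gamma$ is a causal geodesic of $g$ and $\dot z=|\dot\gamma|_g$, then $(\gamma,z)$ is a null geodesic of $G$, which we call a \emph{lift} of $\gamma$. Every null geodesic of $G$ with $\dot z\ge0$ is a lift.

\subsection{Null geodesics as a contact flow}
Suppose $G$ is close to the Minkowski metric of $\mathbb R^{1+d}$, also denoted by $\eta$. For $\xi\in\mathbb R^d\setminus\{0\}$, let $H(t,X,\xi)$ be the positive number for which $-H\,dt+\xi\cdot dX$ is a null covector. Then $H=\mathcal H(G(t,X),\xi)$, where $\mathcal H$ is a fixed smooth function which is homogeneous of degree one in $\xi$ and satisfies $\mathcal H(\eta,\xi)=|\xi|$.

Future directed null geodesics, parametrized by $t$ and with $\xi_i=G(\dot\gamma,\partial_i)$, correspond to the solutions of $X'=H_\xi$, $\xi'=-H_X$. This computation uses only the chain rule, so it is valid for rough metrics. Let $\nu=\xi/|\xi|$ and let $\Pi_\nu$ be the orthogonal projection onto $\nu^\perp$. Then
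\begin{equation}\label{flow}
X'=H_\xi(t,X,\nu),\qquad \nu'=-\Pi_\nu H_X(t,X,\nu),
\end{equation}
and $(\log|\xi|)'=-\nu\cdot H_X(t,X,\nu)$. Solutions of \eqref{flow} are called \emph{trajectories}. A trajectory and the initial value of $|\xi|$ determine the null geodesic together with its affine parametrization.

If $G$ is smooth, we denote by $\Phi_{s,t}$ the flow of \eqref{flow} from time $s$ to time $t$. By homogeneity the Hamiltonian flow preserves the form $\xi\cdot dX$. Hence $\Phi_{s,t}$ preserves the contact distribution $\ker(\nu\cdot dX)$ on $\mathbb R^d\times S^{d-1}$. Vectors in this distribution are called \emph{horizontal}.

\begin{de}\label{controlled}(Controlled metrics)
Let $0<T<\frac1{10}$ and $I=[-T,T]$, and let $\lambda:I\to[1,\infty]$ be a Borel function with $\int_I\lambda^2\le3T$. A smooth Lorentzian metric $G$ on $I\times B_{10}\subset\mathbb R^{1+d}$ is \emph{$(T,\lambda)$-controlled} if
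\[
|G-\eta|\le T,\qquad \|\partial G(t)\|_\alpha\le\lambda(t)\ \text{ for all }t\in I,\qquad \int_I\|\Ric_G(t)\|_\alpha\,dt\le T .
\]
\end{de}

We will decrease $T$ finitely many times, depending only on $n$ and $\alpha$. The constants $C$ never depend on $T$. Note that $\int_I\lambda\le3T$. We fix a time $s_0\in I$ with $\lambda(s_0)\le2$.

Integrating $\partial_tG$ from $s_0$ gives $\|G(t)\|_\alpha\le C$ for all $t$. It follows that for $|\nu|=|\tilde\nu|=1$,
\begin{equation}\label{Hbounds}
\begin{gathered}
|H_\xi-\nu|+|H_{\xi\xi}-\Pi_\nu|\le CT,\qquad |H_X|+|H_{\xi X}|\le C\lambda(t),\\
|H_X(t,X,\nu)-H_X(t,\tilde X,\tilde\nu)|\le C\lambda(t)\big(|X-\tilde X|^\alpha+|\nu-\tilde\nu|\big).
\end{gathered}
\end{equation}
Causal curves have coordinate speed less than $2$. Along a trajectory, $\nu$ and $\log|\xi|$ change by at most $CT$.

\subsection{Regularization}
Smoothing a metric while widening its cones is due to \cite{CG12}. For $C^1$ metrics, the Ricci tensor of the result is estimated by a Friedrichs commutator argument in \cite{G20}. We need the following version.

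\begin{prop}\label{reg}(Approximation with wider cones)
Given $T$, there is $\sigma(n,\alpha,T)\in(0,\frac15)$ with the following property. Let $g$ be a continuous Lorentzian metric on $(-1,1)\times B_{20}$ with $g(0)=\eta$, for which the left side of \eqref{hyp} is at most $\sigma^2$. Then there are a function $\lambda$ and smooth metrics $g_k$ on $I\times B_{10}$ such that
\begin{enumerate}
\item each $G_k=g_k+dz^2$ is $(T,\lambda)$-controlled, and $\|\partial g(t)\|_\alpha\le\lambda(t)$ for a.e.\ $t\in I$;
\item $g_k\to g$ uniformly, and $\partial g_k\to\partial g$ in $L^2_tC^0_x$;
\item $g_k(v,v)\le g(v,v)$ for all $v=(v^0,w)$ with $|w|\le2|v^0|$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $l(t)=\|\partial g(t)\|_\alpha$ and $r(t)=\|\Ric_g(t)\|_\alpha$, with norms taken on $B_{20}$, and extend both functions by zero. There is a time at which $l\le\sigma$. Integrating $\partial_tg$ from that time and using $g(0)=\eta$, we get $\|g(t)-\eta\|_\alpha\le C\sigma$ for all $t$. From now on $t\in I$, $\epsilon$ is small, and norms are taken on $B_{10}$. Put
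\[
m(t)=\int_{t-\epsilon}^{t+\epsilon}l,\qquad f_\epsilon(t)=\frac1\epsilon\int_{t-2\epsilon}^{t+2\epsilon}f\quad\text{for a function $f$ of time.}
\]
For $\zeta\in\mathbb R^{1+n}$ with $|\zeta|\le\epsilon$ we have
\begin{equation}\label{shift}
\|g(t,\cdot)-g((t,\cdot)-\zeta)\|_\alpha\le Cm(t).
\end{equation}
To see this, move in time to some $t'\in(t-\epsilon,t+\epsilon)$ with $l(t')\le m(t)/(2\epsilon)$, translate in space at time $t'$, and then move in time again. Each step contributes at most $Cm(t)$.

Let $\psi^\epsilon$ be a standard mollifier on $\mathbb R^{1+n}$ supported in the ball of radius $\epsilon$. Let $\chi_0$ be smooth with $\mathbf 1_{[-1,1]}\le\chi_0\le\mathbf 1_{[-2,2]}$. Define
\[
\bar g=g*\psi^\epsilon,\qquad \beta(t)=C_0\int\chi_0\Big(\frac{t-\tau}\epsilon\Big)l(\tau)\,d\tau,\qquad g^\epsilon=\bar g-\beta(t)\,dt^2 .
\]
Then $C_0m\le\beta\le C_0\epsilon\,l_\epsilon$. By \eqref{shift}, statement 3 holds for $g^\epsilon$ if $C_0(n,\alpha)$ is large enough. As $\epsilon\to0$ we have $\beta\to0$ uniformly. We also have $\beta'\to0$ in $L^2$, because $l\in L^2$ and $\int\chi_0'=0$. This gives statement 2.

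Next, $\|\partial g^\epsilon(t)\|_\alpha\le Cl_\epsilon(t)\le C\,\mathcal Ml(t)$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Set $\lambda=1+C\mathcal Ml$ with $C\ge1$. This function does not depend on $\epsilon$, it dominates $l$ a.e., and $\|\lambda\|_{L^2(I)}\le\sqrt{2T}+C\sigma$.

It remains to estimate the Ricci tensor. Up to sign, the second derivatives of the metric enter the Riemann tensor through
\[
\tfrac12\big(\partial_b\partial_cg_{ae}+\partial_a\partial_eg_{bc}-\partial_a\partial_cg_{be}-\partial_b\partial_eg_{ac}\big),
\]
and this expression vanishes on $\beta(t)\,dt^2$. So $\Ric_{g^\epsilon}$ differs from $A^{\mu\nu}(g^\epsilon)\partial_\mu\partial_\nu\bar g$ by a term whose $C^\alpha$ norm is at most $C(l_\epsilon)^2$. By \eqref{ricci}, at a point $p$,
\begin{multline*}
A^{\mu\nu}(g^\epsilon)\partial_\mu\partial_\nu\bar g=\big(\Ric_g-B(g)(\partial g,\partial g)\big)*\psi^\epsilon\\
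+\int\partial_\mu\psi^\epsilon(\zeta)\big[A^{\mu\nu}(g^\epsilon(p))-A^{\mu\nu}(g(p-\zeta))\big]\partial_\nu g(p-\zeta)\,d\zeta .
\end{multline*}
By \eqref{shift} and the bound on $\beta$, the square bracket has $C^\alpha$ norm at most $C\epsilon\,l_\epsilon(t)$. Therefore
\[
\|\Ric_{g^\epsilon}(t)\|_\alpha\le C\big((l_\epsilon)^2+(l^2+r)_\epsilon\big)(t),
\]
and the integral of the right side is at most $C\sigma^2$. Statement 1 follows for small $\sigma$, with $g_k=g^{\epsilon_k}$ and $\epsilon_k\to0$.
\end{proof}

\section{Estimates on wave fronts}\label{sec:front}

In this section and the next, $G$ is a $(T,\lambda)$-controlled metric. In particular it is smooth. Fix $o\in B_5$. For $\theta\in S^{d-1}$, let $(F(t,\theta),N(t,\theta))$ be the trajectory with
\[
F(s_0,\theta)=o+\theta,\qquad N(s_0,\theta)=\theta .
\]
It is defined for all $t\in I$, and $F$ takes values in $B_7$. Let $\Sigma_t=F(t,S^{d-1})$. Since the flow preserves horizontality, $N\cdot D_\theta F=0$. We write $\iota$ for the inclusion of a tangent space of $S^{d-1}$ into $\mathbb R^d$.

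\begin{prop}\label{front}(Square integrable bound on the second fundamental form)
If $T$ is small enough, then for every $t\in I$ the front $\Sigma_t$ is an embedded hypersurface with Euclidean unit normal $N$. Its Euclidean shape operator $S$, defined by $D_\theta N=S\,D_\theta F$, and its parametrization satisfy
\begin{equation}\label{frontest}
|S|\le C\lambda(t),\qquad |D_\theta F-\iota|\le CT .
\end{equation}
\end{prop}

\begin{proof}
Let $J$ be the closed interval of those $t\in I$ for which
\begin{equation}\label{boot}
\Big|\int_{s_0}^t\|D_\theta N(\tau)\|_{L^\infty}\,d\tau\Big|\le\sqrt T .
\end{equation}
We will show that $|D_\theta N|\le C\lambda$ on $J$.

\emph{Step 1: the fronts are uniformly $C^{1,\alpha}$.} Differentiating \eqref{flow} gives
\begin{equation}\label{DF}
\partial_tD_\theta F=H_{\xi\xi}D_\theta N+H_{\xi X}D_\theta F .
\end{equation}
By \eqref{Hbounds}, \eqref{boot} and Gr\"onwall's inequality, $|D_\theta F-\iota|\le C\sqrt T$ on $J$. We also have $|F-o-\theta|+|N-\theta|\le CT$. So $\Sigma_t$ is a smooth radial graph
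\[
\Sigma_t=\{o+\varphi(t,\omega)\,\omega:\ \omega\in S^{d-1}\},\qquad \tfrac12\le\varphi\le2,
\]
with outer unit normal $N$, and the map $\theta\mapsto\omega$ is $2$-bi-Lipschitz. H\"older norms in $\theta$ and in $\omega$ are therefore comparable. By \eqref{Hbounds},
\[
\big|\partial_t\big(N(t,\theta)-N(t,\tilde\theta)\big)\big|\le C\lambda(t)\big(|\theta-\tilde\theta|^\alpha+|N(t,\theta)-N(t,\tilde\theta)|\big),
\]
so $\|N(t)\|_\alpha\le C$. Since $\nabla\varphi=-\varphi\,\Pi_\omega N/(N\cdot\omega)$, we obtain
\begin{equation}\label{C1a}
\|\varphi(t)\|_{C^{1,\alpha}}\le C\qquad\text{for }t\in J .
\end{equation}

\emph{Step 2: the expansion controls the front.} Let $L=\partial_t+H_\xi(t,F,N)\cdot\partial_X$. The covector $G(L,\cdot)$ equals $\mu(-H\,dt+N\cdot dX)$, where $\mu$ is a smooth function of $G$ and $N$ which is close to $1$. So the fronts sweep out a null hypersurface with generator $L$. For vector fields $Y,Z$ tangent to $\Sigma_t$, its null second fundamental form is
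\begin{equation}\label{chi}
\chi(Y,Z)=-G(L,\nabla_YZ)=\mu\,SY\cdot Z-G\big(L,\Gamma(Y,Z)\big).
\end{equation}
In the coordinate $\omega$, with $\mathring g$ and $\mathring\nabla$ the round metric and its connection, the bilinear form $SY\cdot Z$ equals
\begin{equation}\label{graph}
\big(\varphi^2+|\nabla\varphi|^2\big)^{-1/2}\big(\varphi^2\mathring g+2\,d\varphi\otimes d\varphi-\varphi\,\mathring\nabla^2\varphi\big).
\end{equation}
Let $h$ and $|\chi|_G$ be the trace and the norm of $\chi$ for the metric induced by $G$ on $\Sigma_t$. Put $E(t)=\|h(t,\cdot)\|_\alpha$, where $h$ is regarded as a function of $\theta$. By \eqref{C1a}--\eqref{graph} and $\|G(t)\|_\alpha\le C$,
\[
h=-a^{AB}\mathring\nabla_A\mathring\nabla_B\varphi+b,\qquad a\ge C^{-1}\mathring g^{-1},\quad\|a\|_\alpha\le C,\quad\|b\|_\alpha\le C\lambda(t).
\]
The bounds on $a$ do not involve $\lambda$. The Schauder estimate \cite[Theorem 6.2]{GT01} on the closed manifold $S^{d-1}$ thus gives $\|\varphi(t)\|_{C^{2,\alpha}}\le C(\lambda(t)+E(t))$. Returning to \eqref{chi} and \eqref{graph}, we find
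\begin{equation}\label{schauder}
|S|\le C(\lambda+E),\qquad \big\||\chi|_G^2\big\|_\alpha\le C(\lambda+E)^2 .
\end{equation}

\emph{Step 3: the expansion is bounded.} Since $dt(L)=1$, we have $\nabla_LL=\kappa L$ with $\kappa=\Gamma^0(L,L)$, and $\|\kappa\|_\alpha\le C\lambda$. At fixed $\theta$, the Raychaudhuri equation reads
\[
\partial_th=\kappa h-|\chi|_G^2-\Ric_G(L,L).
\]
We have $E(s_0)\le C$, because $\Sigma_{s_0}$ is a unit sphere and $\lambda(s_0)\le2$. Integrating and using \eqref{schauder},
\[
E(t)\le C+C\Big|\int_{s_0}^t\big((\lambda+E)^2+\|\Ric_G\|_\alpha\big)\,d\tau\Big|\le C_1+C_1\Big|\int_{s_0}^tE^2\,d\tau\Big|
\]
for some $C_1(n,\alpha)$. The function $E$ is continuous. So if $8C_1^2T<1$, then $E\le2C_1$ on $J$.

As $\lambda\ge1$, \eqref{schauder} now gives $|S|+|D_\theta N|\le C\lambda$ on $J$. The left side of \eqref{boot} is then at most $CT$, which is less than $\sqrt T$ for small $T$. Hence $J=I$. The second bound in \eqref{frontest} follows by inserting $|D_\theta N|\le C\lambda$ into \eqref{DF}.
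\end{proof}

\section{Distortion of the null geodesic flow}\label{sec:dist}

A front controls only the Jacobi fields tangent to it. Conservation of the symplectic form extends this control to all horizontal Jacobi fields.

\begin{lem}\label{jacobi}(Horizontal Jacobi fields)
Let $(X,\nu)$ be a trajectory with $X(s)\in B_3$. Let $(y,w)$ solve the linearization of \eqref{flow} along it, with $\nu(s)\cdot y(s)=0$. Then for all $t\in I$,
\begin{enumerate}
\item $|y(t)|+|w(t)|\le C\lambda(s)\lambda(t)\big(|y(s)|+|w(s)|\big)$;
\item if $y(s)=0$, then $|y(t)-(t-s)w(s)|\le CT\,|t-s|\,|w(s)|$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Proposition \ref{front} with $o=X(s_0)-\nu(s_0)$. The given trajectory is the one with label $\theta=\nu(s_0)$. Let $A(t)=D_\theta F(t,\theta)$, and let $S(t)$ be the shape operator of $\Sigma_t$ at $X(t)$. It is a symmetric endomorphism of $\nu(t)^\perp$. For each $e\perp\theta$, the pair $(Ae,SAe)$ is a horizontal solution of the linearized system.

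Normalize $\xi$ by $|\xi(s_0)|=1$. The Hamiltonian flow preserves $d\xi\wedge dX$. On two horizontal solutions $(y_i,w_i)$ this form takes the value $|\xi|(w_1\cdot y_2-w_2\cdot y_1)$. Put $u=w-Sy\in\nu^\perp$. By the symmetry of $S$,
\[
|\xi(t)|\;u(t)\cdot A(t)e=u(s_0)\cdot e\qquad\text{for all }e\perp\theta .
\]
The quantities $|A-\iota|$, $\big||\xi|-1\big|$ and $|\nu-\theta|$ are all at most $CT$. So for small $T$ we get $|u(t)-u(s_0)|\le CT|u(s_0)|$ for every $t$, and hence
\begin{equation}\label{uconst}
|u(t)-u(s)|\le CT|u(s)| .
\end{equation}
The linearization of the first equation in \eqref{flow} is $y'=H_{\xi\xi}(u+Sy)+H_{\xi X}y$. By \eqref{Hbounds}, \eqref{frontest} and \eqref{uconst},
\begin{equation}\label{yprime}
|y'(t)-u(s)|\le CT|u(s)|+C\lambda(t)|y(t)| .
\end{equation}
Gr\"onwall's inequality gives $|y(t)|\le C\big(|y(s)|+|t-s||u(s)|\big)$. Statement 1 follows, since $|u(s)|\le|w(s)|+C\lambda(s)|y(s)|$ and $|w(t)|\le|u(t)|+C\lambda(t)|y(t)|$.

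If $y(s)=0$, then $u(s)=w(s)$. Statement 2 follows by integrating \eqref{yprime} and using $\int_I\lambda\le3T$.
\end{proof}

\begin{cor}\label{cc}(Distortion estimate)
For $(X,\nu),(\tilde X,\tilde\nu)\in B_2\times S^{d-1}$ and $s,t\in I$,
\[
|\Phi_{s,t}(X,\nu)-\Phi_{s,t}(\tilde X,\tilde\nu)|\le C\lambda(s)\lambda(t)\big(|X-\tilde X|^{1/2}+|\nu-\tilde\nu|\big).
\]
\end{cor}

\begin{proof}
The horizontal distribution is a contact distribution and does not depend on $G$. By the ball-box theorem \cite[Chapter 2]{M02}, the points $(X,\nu)$ and $(\tilde X,\nu)$ are joined in $B_3\times S^{d-1}$ by a horizontal curve of length at most $C|X-\tilde X|^{1/2}$. Every curve in $\{\tilde X\}\times S^{d-1}$ is horizontal, so we may continue to $(\tilde X,\tilde\nu)$ along a great circle. Now apply statement 1 of Lemma \ref{jacobi} to the velocity of the resulting curve.
\end{proof}

\begin{cor}\label{smoothcone}(Light cones)
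Let $-T<s<t<T$ and $X_0\in B_1$. If $T$ is small enough, then
\begin{enumerate}
\item any two trajectories with $X_1(s)=X_2(s)=X_0$ satisfy \eqref{cone};
\item for such a trajectory, there is no timelike curve from $(s,X_0)$ to $(t,X_1(t))$.
\end{enumerate}
\end{cor}

\begin{proof}
For $\nu\in S^{d-1}$ let $\Xi(\nu)=(X(t)-X_0)/(t-s)$, where $X$ comes from the trajectory with data $(X_0,\nu)$ at time $s$. By \eqref{Hbounds} and statement 2 of Lemma \ref{jacobi}, the map $\Xi$ is within $CT$ of the inclusion $S^{d-1}\subset\mathbb R^d$ in the $C^1$ norm. The same is true of the initial velocity $\nu\mapsto H_\xi(s,X_0,\nu)$. Integrating along a shortest arc of the sphere gives statement 1.

For statement 2 we work in the region $\{|\tau|<T,\ 2|\tau|+|X|<3\}$, where $\tau$ denotes the time coordinate. It is globally hyperbolic because causal curves have speed less than $2$. Let $K$ be the set of $X$ such that $(t,X)$ lies in the causal future of $(s,X_0)$. This set is compact and has $X_0$ in its interior. Points reached by timelike curves are interior points of $K$, so every point of $\partial K$ is reached by a null geodesic. That is,
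\[
\partial K\subset\Sigma:=X_0+(t-s)\,\Xi(S^{d-1}).
\]
Every ray from $X_0$ meets $\partial K$. It meets $\Sigma$ exactly once, since $\Xi$ is $C^1$ close to the inclusion. Hence $\Sigma=\partial K$, and no point of $\Sigma$ is reached by a timelike curve.
\end{proof}

\section{Geodesics of the rough metric}\label{sec:limit}

We now fix $T=T(n,\alpha)$ so that the results of Sections \ref{sec:front} and \ref{sec:dist} hold, and take $\sigma$ from Proposition \ref{reg}. Let $g$ be as in Theorem \ref{main} and put $R=\sigma^2/\Lambda<\frac1{20}$. Replacing the components of $g$ by $g(Rt,Rx)$ multiplies both terms on the left of \eqref{hyp} by at most $R$. The conclusions of the theorem are invariant under this rescaling. With $c=T\sigma^2$, we may therefore assume that $g$ satisfies the hypotheses of Proposition \ref{reg} and that
\[
D=\{2|t|+|x|<T\}.
\]
Let $g_k$, $G_k$ and $\lambda$ be given by that proposition, and let $\Phi^k$ be the flow of $G_k$. The bounds \eqref{Hbounds} hold for a.e.\ $t$ for the rough metric $G=g+dz^2$ as well.

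\subsection{Uniqueness of trajectories}
The trajectories of $G_k$ satisfy $|X'|+|\nu'|\le C\lambda$, and the right sides of \eqref{flow} converge in $L^1_tC^0$. By the Arzel\`a--Ascoli theorem, any sequence of $G_k$-trajectories starting in $B_2\times S^{d-1}$ has a subsequence which converges uniformly to a $G$-trajectory. In particular $G$-trajectories exist for all such data. The next lemma shows that there are no others.

\begin{lem}\label{unique}(Every trajectory is a limit)
Let $P=(X,\nu)$ be a $G$-trajectory on an interval in $I$ which contains $a$ and $b$. If $X(a)\in B_1$ and $\lambda(b)<\infty$, then $\Phi^k_{a,b}P(a)\to P(b)$ as $k\to\infty$.
\end{lem}

\begin{proof}
We assume $a<b$, as the other case is symmetric. Divide $[a,b]$ into intervals $J_1,\dots,J_m$ of equal length $\delta$. Let $\ell_i\ge1$ be the average of $\lambda$ over $J_i$, and put $\ell_0=\ell_{m+1}=1$. Choose $t_i\in J_i$ with $\lambda(t_i)\le\ell_i$, and put $t_0=a$ and $t_{m+1}=b$. For $1\le i\le m+1$,
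\[
t_i-t_{i-1}\le2\delta,\qquad \int_{t_{i-1}}^{t_i}\lambda\le\delta(\ell_{i-1}+\ell_i).
\]

Let $(\tilde X,\tilde\nu)$ be any $G$-trajectory on $[t_{i-1},t_i]$ which agrees with $P$ at $t_{i-1}$. Both have bounded speed, so $|X-\tilde X|\le C\delta$. By \eqref{Hbounds},
\[
|\nu'-\tilde\nu'|\le C\lambda\big(\delta^\alpha+|\nu-\tilde\nu|\big),\qquad |X'-\tilde X'|\le C|\nu-\tilde\nu|+C\lambda|X-\tilde X| .
\]
Applying Gr\"onwall's inequality to each of these in turn gives
\[
|\nu-\tilde\nu|\le C\delta^{1+\alpha}(\ell_{i-1}+\ell_i),\qquad |X-\tilde X|\le C\delta^{2+\alpha}(\ell_{i-1}+\ell_i).
\]
Hence, at time $t_i$,
\begin{equation}\label{step}
|X-\tilde X|^{1/2}+|\nu-\tilde\nu|\le C\delta^{1+\alpha/2}(\ell_{i-1}+\ell_i).
\end{equation}

Every limit point of $\Phi^k_{t_{i-1},t_i}P(t_{i-1})$ as $k\to\infty$ is the endpoint of such a trajectory. We write
\[
P(b)-\Phi^k_{a,b}P(a)=\sum_{i=1}^{m+1}\Big(\Phi^k_{t_i,b}P(t_i)-\Phi^k_{t_i,b}\big(\Phi^k_{t_{i-1},t_i}P(t_{i-1})\big)\Big).
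\]
For $i\le m$ we apply Corollary \ref{cc} to $\Phi^k_{t_i,b}$. For $i=m+1$ this map is the identity. Together with \eqref{step}, this gives
\begin{align*}
\limsup_{k\to\infty}|P(b)-\Phi^k_{a,b}P(a)|&\le C\lambda(b)\,\delta^{\alpha/2}\sum_{i=1}^{m+1}\delta\,\ell_i(\ell_{i-1}+\ell_i)\\
&\le C\lambda(b)\,\delta^{\alpha/2}\Big(\delta+\int_I\lambda^2\Big),
\end{align*}
where we used $\delta\ell_i^2\le\int_{J_i}\lambda^2$ for $1\le i\le m$. Letting $m\to\infty$ finishes the proof.
\end{proof}

\begin{prop}\label{roughcone}(Light cones of the rough metric)
Let $|s|<T$ and $X_0\in B_1$.
\begin{enumerate}
\item For each $\nu\in S^{d-1}$ there is exactly one $G$-trajectory with data $(X_0,\nu)$ at time $s$. It is the uniform limit of the $G_k$-trajectories with the same data.
\item Any two of these trajectories satisfy \eqref{cone} for $s\le t<T$.
\item For such a trajectory and $s<t<T$, there is no $C^1$ timelike curve of $G$ from $(s,X_0)$ to $(t,X(t))$.
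\end{enumerate}
\end{prop}

\begin{proof}
The function $\lambda$ is finite a.e. So Lemma \ref{unique} and equicontinuity give statement 1. Statement 2 then follows from Corollary \ref{smoothcone}.

Suppose that $\tau\mapsto(\tau,Y(\tau))$ is a curve as in statement 3. Since $G$ is continuous, there is $\rho>0$ such that the curves
\begin{equation}\label{tilt}
\tau\mapsto\Big(\tau,\ Y(\tau)+\frac{\tau-s}{t-s}\,e\Big),\qquad|e|<\rho,
\end{equation}
are timelike for $G$. By statement 3 of Proposition \ref{reg}, they are timelike for every $G_k$. For large $k$, the $G_k$-trajectory with the same data is within $\rho$ of $X(t)$ at time $t$. This contradicts statement 2 of Corollary \ref{smoothcone}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We always lift geodesics with $z=0$ at the initial point. Statements 1 and 3 are then statements 1 and 2 of Proposition \ref{roughcone}. It remains to prove statement 2. Suppose there is a future directed causal curve in $D$ from $p$ to $q\ne p$.

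\emph{Some geodesic from $p$ to $q$ is longest.} By statement 3 of Proposition \ref{reg}, every $g$-causal curve $\beta$ from $p$ to $q$ is $g_k$-causal, and $L_g(\beta)\le L_{g_k}(\beta)$. The smooth spacetime $(D,g_k)$ is globally hyperbolic, since $D$ is a causal diamond of $-4dt^2+|dx|^2$ and this metric has wider cones. By the Avez--Seifert theorem \cite{BEE96}, it contains a longest causal curve $\gamma_k$ from $p$ to $q$, and $\gamma_k$ is a geodesic.

A subsequence of the lifts of $\gamma_k$ converges to the lift of a causal $g$-geodesic $\gamma^*$ from $p$ to $q$. This geodesic lies in $D$ because its coordinate speed is at most $2$. The coordinate $z$ records length, so along the subsequence
\[
L_g(\gamma^*)=\lim L_{g_k}(\gamma_k)\ge L_g(\beta)
\]
for every $\beta$ as above.

\emph{There is no other causal geodesic from $p$ to $q$.} Let $\gamma$ be such a geodesic, and suppose that $L_g(\gamma)<L_g(\gamma^*)$. Then $\gamma^*$ is timelike. Let $(\gamma^*,z^*)$ be its lift. The curve
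\[
\Big(\gamma^*,\ \frac{L_g(\gamma)}{L_g(\gamma^*)}\,z^*\Big)
\]
is $C^1$ and timelike for $G$, and it has the same endpoints as the lift of $\gamma$. This contradicts statement 3 of Proposition \ref{roughcone}. So the lifts of $\gamma$ and $\gamma^*$ have the same endpoints. By \eqref{cone} they have the same initial direction, and therefore $\gamma=\gamma^*$ up to parametrization.

\emph{There is no other longest curve.} Let $\beta$ be a causal curve from $p$ to $q$ with $L_g(\beta)=L_g(\gamma^*)$, and let $r\ne p,q$ be a point on it. Replace the parts of $\beta$ before and after $r$ by the longest geodesics with the same endpoints. The result is again a longest curve. Let $v_1$ and $v_2$ be its one-sided velocities at $r$, normalized by $dt(v_i)=1$.

Suppose $v_1\ne v_2$. Then $v_1+v_2$ is timelike and $|v_1+v_2|_g>|v_1|_g+|v_2|_g$. The part of the curve within time $\delta$ of $r$ has length $\delta(|v_1|_g+|v_2|_g)+o(\delta)$. The straight segment with the same endpoints is timelike for small $\delta$ and has length $\delta|v_1+v_2|_g+o(\delta)$. This is a contradiction.

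Hence $v_1=v_2$, and by statement 1 the two pieces form a single geodesic. It must be $\gamma^*$, so $r$ lies on $\gamma^*$. Since $r$ was arbitrary, $\beta$ is a reparametrization of $\gamma^*$.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Rough solutions of the Einstein equations}

\begin{proof}[Proof of Corollary \ref{holder}]
Choose a chart centred at the given point with $g(0)=\eta$. After dilating the chart and multiplying $g$ by a constant, the chart contains $[-1,1]\times\overline B_1$ and we still have $g(0)=\eta$. Then \eqref{hyp} holds for some $\Lambda$.
\end{proof}

The existence theory for $H^s$ data with $s>2$ rests on a Strichartz estimate with a small gain of derivatives. On the slab of existence one has, for some $\delta\in(0,1)$,
\begin{equation}\label{strichartz}
\|\partial g\|^2_{L^2_tL^\infty_x}+\sum_{j\ge1}2^{2\delta j}\|P_j\partial g\|^2_{L^2_tL^\infty_x}\le M .
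\end{equation}
Here $P_j$ is the Littlewood--Paley projection to spatial frequencies of size $2^j$, and $M$ is controlled by the norm of the data. The estimate is stated in this form in \cite[Section 1.2]{W17}. It also follows from the linear estimates of \cite[Section 1]{ST05} and Duhamel's formula.

\begin{proof}[Proof of Corollary \ref{sobolev}]
For $\alpha<\delta$, the estimate \eqref{strichartz} bounds $\|\partial g\|^2_{L^2_tC^\alpha_x}$ by a multiple of $M$. Place the origin at the given point. Since the slices are spacelike, a linear change of coordinates $(t,x)\mapsto(at,Ax+bt)$ makes $g(0)=\eta$. Such a change preserves the slices, so it preserves the class $L^2_tC^\alpha_x$. We then dilate as above and apply Theorem \ref{main} with $\Ric_g=0$.
\end{proof}

\subsection{The exponential map, push-up and isometries}

\begin{proof}[Proof of Theorem \ref{apps}]
By a diamond we mean a neighbourhood $D$ given by Theorem \ref{main}.

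\emph{Statement 1.} Causal geodesics are locally maximizing by statement 2 of Theorem \ref{main}. Conversely, causal curves in a diamond between two nearby points stay near these points. So a short enough piece of a locally maximizing curve is longest in the diamond, and is therefore a geodesic. In particular the class of unparametrized causal geodesics does not depend on the chart.

\emph{Statement 2.} Injectivity follows from statement 2 of Theorem \ref{main}. Let $p$ be the origin of the chart. For $(1,w)$ timelike at $p$ and $t>0$, let $x(t,w)$ and $z(t,w)$ be the position and the length at time $t$ of the geodesic with initial direction $(1,w)$. By \eqref{cone}, both are locally Lipschitz in $(t,w)$. Moreover $\partial_tz$ is locally bounded below by a positive constant, because the $z$-component of $\xi$ is conserved and $|\xi|$ changes by a bounded factor. So $(t,w)$ and the vector $v=z(t,w)\,(1,w)/|(1,w)|_g$ determine each other in a locally bi-Lipschitz way, and $\exp_pv=(t,x(t,w))$.

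It remains to bound $|w_1-w_2|$ locally by a multiple of $|e|$, where $e=x(t,w_2)-x(t,w_1)$. Tilt the first geodesic by $e$ as in \eqref{tilt}. For $w_1,w_2$ near a fixed direction, the tilted curve is uniformly timelike. Since $\partial g\in L^1_tL^\infty_x$, its length differs from $z(t,w_1)$ by $O(|e|)$. The second geodesic is longest, so $z(t,w_2)\ge z(t,w_1)-O(|e|)$. By symmetry $|z(t,w_1)-z(t,w_2)|=O(|e|)$, and \eqref{cone} gives $|w_1-w_2|=O(|e|)$. Past directed vectors are treated in the same way.

\emph{Statement 3.} Some piece of the curve lies in a single diamond and is not a null geodesic. By Theorem \ref{main}, its endpoints are joined by a timelike geodesic. Cut the rest of the curve into finitely many pieces, each contained in a diamond.

Suppose a piecewise $C^1$ timelike curve ends where one of these pieces begins. A short final part of it, followed by that piece, lies in one diamond and has positive length. It can therefore be replaced by a timelike geodesic. We repeat this step forwards until we reach $q$, and backwards until we reach $p$.

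\emph{Statement 4.} Let $Z$ be the closed set of points $p$ with $F(p)=p$ and $dF_p=\mathrm{id}$. By statement 1, $F$ maps unit speed timelike geodesics to unit speed timelike geodesics. By uniqueness, it fixes pointwise every timelike geodesic through a point of $Z$.

Let $p\in Z$ and let $D$ be a diamond around $p$. For $r\in D$, the sets $I^\pm(r)$ of points reached from $r$ by future or past directed $C^1$ timelike curves in $D$ are open, as in \eqref{tilt}. By Theorem \ref{main}, they are covered by timelike geodesics from $r$. So $I^\pm(r)\subset Z$ whenever $r\in Z\cap D$. Choose $q\in I^+(p)$. Then $q\in Z$ and $p\in I^-(q)\subset Z$. Thus $Z$ is open, and $Z=M$.
\end{proof}

\subsection{Continuity of the Ricci tensor is not enough}\label{sub:example}
Near the line $x=0$ in $\mathbb R^{1+3}$, let
\[
g=-e^{2V}dt^2+e^{-2V}|dx|^2,\qquad V(x)=(x_1^2-x_2^2)\log\log\frac1{|x|}.
\]
This metric is $C^{1,\alpha}$ for every $\alpha<1$. The nonzero components of its Ricci tensor are
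\[
\Ric_{00}=e^{4V}\Delta V,\qquad \Ric_{ij}=\Delta V\,\delta_{ij}-2\,\partial_iV\partial_jV .
\]
They are continuous, because $\Delta V=O\big(1/\log\frac1{|x|}\big)$.

The line $x=0$ is a timelike geodesic, and its length over $[0,\tau]$ is $\tau$. Compare it with the curve $x(t)=(a\sin(\pi t/\tau),0,0)$. Along this curve $V\ge x_1^2\log\log\frac1a$. So for small $a$ its length is at least
\[
\int_0^\tau(1+V)(1-|x'|^2)\,dt\ \ge\ \tau+\frac{\tau a^2}4\log\log\frac1a-\frac{\pi^2a^2}{2\tau}\ >\ \tau .
\]
Hence the line does not maximize between any two of its points, in any neighbourhood.

\end{document}
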